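\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Const}{C_{\sharp}}
\newcommand{\mme}{\mu_{\scriptscriptstyle\operatorname{BM}}}
\newcommand{\Rbm}{\cR_{\scriptscriptstyle\operatorname{BM}}}
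\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[The exact mixing rate of the measure of maximal entropy]{The exact mixing rate of the measure of maximal entropy for Anosov maps of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact exponential rate of mixing of the measure of maximal entropy of a smooth Anosov diffeomorphism of a surface, for observables of any given regularity. We also identify all the Ruelle-Pollicott resonances of this measure, with multiplicity, in terms of the SRB resonances of the map and of its inverse. In particular, for an area preserving map the correlations of smooth observables are all $o(e^{-2n\htop})$ only if the map is smoothly conjugate to a linear one. Finally, we show that the known decay, exponentially faster than $e^{-n\htop}$, holds as soon as the map and the observables are $\cC^{1+\alpha}$, and that neither assumption can be lowered to $\cC^1$.
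\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The correlations of a smooth Anosov diffeomorphism have an asymptotic expansion in decaying exponentials, the Ruelle-Pollicott resonances \cite{GL06,BT07,GL08}. The general theory says little about their position. For the SRB measure there are nonlinear examples in which all of them have been computed \cite{SBJ17}. For the measure of maximal entropy, as noted in \cite{Galli}, a complete list was available only for linear maps.

On surfaces, however, the measure of maximal entropy $\mme$ is known to mix very fast. Butterley, Kiamari and Liverani \cite[Section 5]{BKL22}, following Baladi \cite{Baladi22} and Forni \cite{Forni22}, proved that for each $\cC^\infty$ Anosov map $f$ of a surface there are $r\in\bN$, $C>0$ and $\kappa<1$ for which
\begin{equation}\label{eq:BKL}
\left|\int g\circ f^n\, h\,d\mme-\int g\,d\mme\int h\,d\mme\right|\leq C\|g\|_{\cC^r}\|h\|_{\cC^r}\,e^{-n\htop}\kappa^n .
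\end{equation}
Their proof compares the spectra of the pushforward on forms of different degrees. Galli \cite{Galli} has since extended the method to higher dimensions.

Our purpose is to find the optimal form of \eqref{eq:BKL}: the best $\kappa$ for each $r$, the least $r$, and the least regularity of $f$. Knowing the spectrum of the transfer operator is not enough for this. The operator acts on one forms, which have two components, whereas the observables are scalar, so an eigenvalue may be absent from every correlation. Our main observation is that this happens only when one of the invariant foliations is $\cC^\infty$.

In section \ref{sec:results} we state the results. The best $\kappa$ is the largest of two pressure terms, the leading nontrivial SRB resonances of $f$ and $f^{-1}$ (in modulus), and $e^{-\htop}$. The last number is omitted exactly when $\mme$ is the SRB measure of $f$ or of $f^{-1}$.

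In section \ref{sec:currents} we set up the action on currents and compute its spectrum.

In section \ref{sec:visible} we decide which eigenvalues appear in the correlations.

In section \ref{sec:finite} we obtain matching upper and lower bounds for observables of finite smoothness.

In section \ref{sec:low} we treat $\cC^{1+\alpha}$ maps by a different argument, which uses no spectral theory on forms.

Finally, in section \ref{sec:conclusion} we compare with earlier work. Three geometric lemmata are proved in the Appendix.

\section{Anosov maps of surfaces: the results}\label{sec:results}
A closed connected surface which carries an Anosov diffeomorphism $f$ is a torus, so we let $f$ act on $\bT^2=\bR^2/\bZ^2$. Unless otherwise stated, $f$ is $\cC^\infty$. Let $A\in GL(2,\bZ)$ be its action on homology and $\lambda_u,\lambda_s$ the eigenvalues of $A$, so that
\[
\Lambda:=e^{\htop}=|\lambda_u|=|\lambda_s|^{-1}.
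\]
There is a homeomorphism $H$, homotopic to the identity and H\"older together with its inverse, such that $H\circ f=A\circ H$ and $H_*\mme$ is Lebesgue measure.\footnote{For this, and for the classical facts on invariant foliations, distortion, pressure and SRB measures used below, see \cite{Bowen75,KH95}. We write $\Const$ for a constant which may depend on $f$ and on fixed parameters, but not on the time or on the functions being estimated.} We call $\mu_+$ and $\mu_-$ the SRB measures of $f$ and $f^{-1}$, and we set
\[
\Cor_n(g,h)=\int g\circ f^n\,h\,d\mme-\mme(g)\mme(h).
\]

Let $m$ be either Lebesgue measure or $\mme$. For $g,h\in\cC^\infty$ and $\ve>0$,
\begin{equation}\label{eq:expansion}
\int g\circ f^n\,h\,dm=\sum_{|\xi|\geq\ve}\xi^n c_\xi(n;g,h)+o(\ve^n),
\end{equation}
where the sum is finite and $c_\xi$ is a polynomial in $n$ whose coefficients are bilinear forms of finite rank (see \cite{GL06,GL08}, or section \ref{sec:currents}). The \emph{multiplicity} of $\xi$ is the rank of $c_\xi(0;\cdot,\cdot)$. It vanishes only if $c_\xi\equiv0$, because $\xi^jc_\xi(j;g,h)=c_\xi(0;g\circ f^j,h)$. By mixing, $\xi=1$ has multiplicity one and all the other terms have $|\xi|<1$. We denote by $\cR(f,m)$ the list of the $\xi\neq1$, repeated according to multiplicity, and we put
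\[
\Rbm=\cR(f,\mme),\qquad \cR_\pm=\cR(f^{\pm1},\operatorname{Leb}).
\]
Thus $\cR_\pm$ are the nontrivial eigenvalues of the SRB transfer operators of $f^{\pm1}$. Let $\rho_\pm$ be the largest modulus in $\cR_\pm$, or zero if the list is empty, and define
\[
\kappa_\infty=\begin{cases}
\max\{\rho_+,\rho_-,e^{-\htop}\}&\text{if }\mme\notin\{\mu_+,\mu_-\},\\
\max\{\rho_+,\rho_-\}&\text{otherwise.}
\end{cases}
\]
Finally, let $P_+(p)$ and $P_-(p)$ be the topological pressures of $-p\ln\|Df|_{E^u}\|$ and $p\ln\|Df|_{E^s}\|$. Both decrease strictly to $-\infty$, with $P_\pm(0)=\htop$ and $P_\pm(1)=0$.

\begin{thm}\label{thm:rate}
For all real $p,q>0$,
\[
\lim_{n\to\infty}\Big(\sup_{\|h\|_{\cC^p}\leq1,\ \|g\|_{\cC^q}\leq 1}|\Cor_n(g,h)|\Big)^{1/n}=e^{-\htop}\kappa(p,q),
\]
where $\kappa(p,q)=\max\{e^{P_+(p)},e^{P_-(q)},\kappa_\infty\}$.
\end{thm}

So \eqref{eq:BKL} holds for every $\kappa>\kappa(r,r)$ and for no $\kappa<\kappa(r,r)$. Moreover $\kappa(r,r)<1$ if and only if $r>1$. The Theorem is proved in section \ref{sec:finite}. It rests on the following description of all the resonances, proved in section \ref{sec:visible}. The symbol $\uplus$ denotes a union in which multiplicities add up.

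\begin{thm}\label{thm:res}\
\begin{enumerate}[(a)]
\item If $\mme\notin\{\mu_+,\mu_-\}$, then $\Rbm=\{\lambda_s\lambda_u^{-1}\}\uplus\lambda_s\cR_-\uplus\lambda_u^{-1}\cR_+$.
\item If $\mme=\mu_+$, then $\Rbm=\cR_+=\lambda_s\cR_-$.
\item If $\mme=\mu_-$, then $\Rbm=\cR_-=\lambda_u^{-1}\cR_+$.
\end{enumerate}
In particular, the largest modulus in $\Rbm$ is $e^{-\htop}\kappa_\infty$ (zero if $\Rbm$ is empty).
\end{thm}

\begin{cor}\label{cor:rigid}
If $\Cor_n(g,h)=o(e^{-2n\htop})$ for all $g,h\in\cC^\infty$, then $\mme\in\{\mu_+,\mu_-\}$. When $f$ preserves a smooth area, such a decay holds if and only if $f$ is $\cC^\infty$ conjugate to $A$.
\end{cor}

\begin{rem}
In case (b) every periodic orbit has unstable exponent $\htop$, see Lemma \ref{lem:smooth}, and case (c) is symmetric. Hence case (a) holds on an open and dense set of Anosov maps.
\end{rem}

\begin{rem}
For $0<|a|<1$ let $b(z)=(z-a)/(1-\bar az)$ and $f(z,w)=(zb(z)w,b(z)w)$, where $|z|=|w|=1$. By \cite[Theorem 1.1]{SBJ17}, this area preserving Anosov map has $\cR_+=\cR_-=\{(-a)^j\}_{j\geq1}\uplus\{(-\bar a)^j\}_{j\geq1}$. This rules out (b) and (c). Thus $\Rbm$ consists of $\Lambda^{-2}$ and two copies of $\Lambda^{-1}\cR_+$, where $\Lambda=(3+\sqrt5)/2$. Here $\kappa_\infty=\max\{|a|,\Lambda^{-1}\}$. So the threshold in Corollary \ref{cor:rigid} is attained, and no $\kappa<1$ works in \eqref{eq:BKL} for this whole homotopy class.
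\end{rem}

Our last result concerns the regularity needed for \eqref{eq:BKL}.

\begin{thm}\label{thm:low}
Let $f$ be an Anosov diffeomorphism of $\bT^2$ of class $\cC^{1+\alpha}$, $\alpha>0$.
\begin{enumerate}[(a)]
\item For each real $r>1$ there are $C>0$ and $\kappa<1$ such that \eqref{eq:BKL} holds for all $g,h\in\cC^r$.
\item For Lipschitz $g,h$ we have $|\Cor_n(g,h)|\leq\Const\|g\|_{\operatorname{Lip}}\|h\|_{\operatorname{Lip}}\,e^{-n\htop}$.
\item Suppose that $f$ is $\cC^\infty$ and let $0<\ve_n\to0$. There are $g\in\cC^\infty$ and $h\in\cC^1$ such that $\ve_n^{-1}e^{n\htop}\Cor_n(g,h)$ is unbounded. There are also $\cC^1$ Anosov maps, arbitrarily $\cC^1$ close to $f$, for which this happens with $g,h\in\cC^\infty$.
\end{enumerate}
\end{thm}

\section{The action on currents}\label{sec:currents}
\subsection{Coordinates}\ \\
Let $(u,s)$ be linear coordinates on $\bR^2$ in which $A=\operatorname{diag}(\lambda_u,\lambda_s)$ and $du\wedge ds$ is the standard area. For a covector $k$ we write $k\cdot x=k_uu+k_ss$ and $|k|=\max\{|k_u|,|k_s|\}$. After rescaling $u$ and $s$ we may assume that $|k_u|\neq|k_s|$ for all $k\in\bZ^2\setminus\{0\}$.

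Let $(U,S)$ be the components of a lift of $H$. The stable leaves are the level sets of $U$, and the unstable leaves those of $S$. Both foliations are minimal on $\bT^2$. The next two lemmata are proved in the Appendix. The first is classical.

\begin{lem}\label{lem:smooth}
The following are equivalent: (i) $E^s$ is $\cC^\infty$; (ii) $U$ is a $\cC^\infty$ submersion; (iii) $\mme=\mu_+$.
\end{lem}

\begin{lem}\label{lem:coord}
After a $\cC^\infty$ conjugacy homotopic to the identity, $E^s$ and $E^u$ are spanned by $X=\partial_s+\theta\partial_u$ and $Y=\partial_u+\tilde\theta\partial_s$, with $|\theta|,|\tilde\theta|\leq\frac1{10}$. Moreover $S$ increases along $X$ and $U$ increases along $Y$. If $\mme=\mu_+$, we may also require that $U=u$.
\end{lem}

We use these coordinates until the end of section \ref{sec:finite}. Unstable leaves are parametrised by $u$ and stable leaves by $s$. Replacing $f$ by $f^{-1}$ exchanges the roles of $u$ and $s$, and we will freely use the resulting symmetric version of each statement.

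\subsection{The Banach spaces}\ \\
Since the cones are now constant, we can use weighted Fourier series, in the spirit of \cite{FR06,BT07}. For $k\in\bZ^2$ let $\iota(k)=\pm\lfloor\log_2(1+|k|)\rfloor$, with the plus sign when $|k_u|>|k_s|$. For $N\in\bZ$, let $\cB^{N,\ell}$ be the Hilbert space of $\ell$-forms with distributional coefficients (currents) such that
\[
\|\alpha\|_N^2=\sum_k4^{N\iota(k)}|\hat\alpha(k)|^2<\infty .
\]
The pairing $\langle\alpha,\beta\rangle=\int\beta\wedge\alpha$ identifies its dual with $\cB^{-N,2-\ell}$. We call $\cX^\ell$ the space of currents which belong to $\cB^{N,\ell}$ for all large $N$. Likewise, $\cY^\ell$ consists of those which belong to $\cB^{-N,\ell}$ for all large $N$. As usual, $f_*=(f^{-1})^*$.

We will often use the following elementary fact, which we call \emph{uniqueness of expansions}. If the $c_\nu$ are polynomials and a finite sum $\sum_{|\nu|\geq\ve}\nu^nc_\nu(n)$ is $o(\ve^n)$, then all the $c_\nu$ vanish.

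\begin{prop}\label{prop:spectral}
There is $n_0$ such that $f_*^n$ is bounded on $\cB^{N,\ell}$ for all $n\geq n_0$ and $N\geq1$. There are finite rank projectors $\Pi_\nu:\cX^\ell\to\cX^\ell$, $\nu\in\bC\setminus\{0\}$, with the following properties. The range $V^\ell_\nu$ of $\Pi_\nu$ is the image of the smooth forms, it is $f_*$ invariant, and $f_*-\nu$ is nilpotent on it. For each $\ve>0$, only finitely many $\Pi_\nu$ with $|\nu|\geq\ve$ are nonzero. For all large $N$ these are bounded on $\cB^{N,\ell}$, and
\begin{equation}\label{eq:spectral}
\Big\|f_*^n-\sum_{|\nu|\geq\ve}f_*^n\Pi_\nu\Big\|_{\cB^{N,\ell}\to\cB^{N,\ell}}=o(\ve^n).
\end{equation}
\end{prop}
\begin{proof}
Let $l\neq0$ be a covector and $k=l\circ D_xf^n$. If $|l_u|\geq|l_s|$, then $|l(Y)|\geq\frac9{10}|l|$. Hence, for large $n$, $|k(Y)|/|l|$ is large and $|k(X)|/|l|$ is small. Together with the symmetric argument, this gives $n_0$ such that, for $n\geq n_0$,
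\begin{equation}\label{eq:cones}
\begin{split}
|l_u|\geq|l_s|&\ \Longrightarrow\ |k_u|>|k_s|\text{ and }|k|>3|l|,\\
|k_u|\leq|k_s|&\ \Longrightarrow\ |l_u|<|l_s|\text{ and }|l|>3|k|.
\end{split}
\end{equation}
Fix $n\geq n_0$. The pairs $(k,l)$ which violate \eqref{eq:cones} form a closed cone. By compactness, on this cone $|k-l\circ D_xf^n|\geq c(|k|+|l|)$ for some $c>0$ and all $x$. The cone contains all but finitely many of the integer pairs with $\iota(l)\geq\iota(k)$.

The matrix elements of $f_*^n$ from frequency $k$ to frequency $l$ have the form $\int b(x)e^{2\pi i(k\cdot x-l\cdot f^nx)}dx$, with $b$ smooth. Integrating by parts, those with $\iota(l)\geq\iota(k)$ decay faster than any power of $|k|+|l|$. So they define a Hilbert--Schmidt operator on $\cB^{N,\ell}$. If $Q_i$ is the projection on the frequencies with $\iota(k)=i$, the remaining part of $f_*^n$ is $\sum_{j\geq1}\sum_iQ_{i-j}f_*^nQ_i$. By orthogonality its norm is at most $\sum_{j\geq1}2^{-Nj}\|f_*^n\|_{L^2}$. Thus $f_*^n$ is bounded, and its essential spectral radius tends to zero as $N\to\infty$.

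Given $\ve$ and a large $N$, let $\Pi$ be the spectral projector of $f_*^{n_0}$ for $\{|z|\geq\ve^{n_0}\}$. It has finite rank and commutes with $f_*^n$ for $n\geq n_0$. Its range $V$ satisfies $f_*V=f_*^{n_0+1}V\subset V$. Splitting $V$ into generalised eigenspaces of $f_*$ defines the $\Pi_\nu$ and gives \eqref{eq:spectral}.

By uniqueness of expansions, $\Pi_\nu\alpha$ is determined by the sequence of currents $f_*^n\alpha$, so it does not depend on $N$ or $\ve$. Since smooth forms are dense and the rank is finite, the range is the image of the smooth forms. It is therefore independent of $N$, and so lies in $\cX^\ell$.
\end{proof}

From now on $T=f^{n_0}$.

\subsection{Anisotropic cohomology}\ \\
Let $\Sigma_\ell$ be the list in which each $\nu$ appears $\dim V^\ell_\nu$ times. Since $f_*h=h\circ f^{-1}$ and $\langle f^n_*(h\,du\wedge ds),g\rangle=(\det A)^n\int g\circ f^n\,h\,dx$, we have
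\begin{equation}\label{eq:sigma02}
\Sigma_0=\{1\}\uplus\cR_-,\qquad\Sigma_2=(\det A)\big(\{1\}\uplus\cR_+\big).
\end{equation}
The following is the cohomological argument of \cite{BKL22,DR20,Galli}, with multiplicities.

\begin{lem}\label{lem:cohomology}
$\Sigma_1=\{\lambda_s^{-1},\lambda_u^{-1}\}\uplus\cR_-\uplus(\det A)\cR_+$.
\end{lem}
\begin{proof}
Both $d$ and the Hodge homotopy $d^*\Delta^{-1}$ are Fourier multipliers of polynomial growth, so they preserve $\cX^\bullet$. Hence the cohomology of $(\cX^\bullet,d)$ is $H^\bullet(\bT^2,\bC)$. By uniqueness of expansions, $\Pi_\nu$ commutes with $d$ and induces in cohomology the spectral projector of $f_*$ at $\nu$.

Thus the finite dimensional complex $V^0_\nu\to V^1_\nu\to V^2_\nu$ is a direct summand of $\cX^\bullet$, and its cohomology is the $\nu$-eigenspace of $f_*$ on $H^\bullet(\bT^2,\bC)$. The eigenvalues in cohomology are $1$ in degree zero, $\lambda_s^{-1}$ and $\lambda_u^{-1}$ in degree one, and $\det A$ in degree two. Equating Euler characteristics and using \eqref{eq:sigma02} gives the Lemma.
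\end{proof}

\subsection{Currents carried by the leaves}\label{sec:leaves}\ \\
Let $\phi$ and $\psi$ be compactly supported continuous functions on an unstable leaf $W^u$ and on a stable leaf $W^s$, respectively. We set
\[
I_n(\phi,\psi)=\sum_{x\in W^u\cap f^{-n}W^s}\phi(x)\psi(f^nx),\qquad|\phi|_R=\sum_{i\in\bZ}\|\phi\|_{\cC^R([i,i+1])},
\]
and we define $|\psi|_R$ likewise.\footnote{A different origin on the leaf changes $|\cdot|_R$ by a bounded factor.} For smooth $\phi,\psi$ we define currents by $\langle[\phi],\beta\rangle=\int_{W^u}\phi\beta$ and $\langle\alpha,[\psi]\rangle=\int_{W^s}\psi\alpha$.

The Fourier coefficients of $[\phi]$ are bounded by $\Const|\phi|_0$. When $|k_u|>|k_s|$, integration by parts improves this to $\Const|k|^{-R}|\phi|_R$. Therefore, for $N\geq2$,
\begin{equation}\label{eq:leafnorm}
\|[\phi]\|_N\leq\Const|\phi|_{N+2},\qquad\|[\psi]\|_{-N}\leq\Const|\psi|_{N+2}.
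\end{equation}
The leaves cross transversally and always with the same sign, so by mollifying we find $\langle[\phi],[\psi]\rangle=I_0(\phi,\psi)$. Since $f_*[\phi]=\sign(\lambda_s)[\phi\circ f^{-1}]$, it follows that
\begin{equation}\label{eq:intersection}
I_n(\phi,\psi)=\sign(\lambda_s)^n\langle f_*^n[\phi],[\psi]\rangle .
\end{equation}

Fix $\chi\in\cC^\infty_c(\bR^2)$ whose integer translates add up to one. For functions $h,g$ on $\bT^2$, let $h_\sigma$ be the restriction of $\chi h$ to $\{S=\sigma\}$, and let $g^\tau$ be the restriction of $\chi g$ to $\{U=\tau\}$. We regard these as functions on leaves in $\bT^2$. Changing variables by $H$, we get
\begin{equation}\label{eq:fubini}
\iint I_n(h_\sigma,g^\tau)\,d\sigma\,d\tau=\Lambda^n\int g\circ f^n\,h\,d\mme .
\end{equation}
For smooth $h,g$, the currents $h\,dS=\int[h_\sigma]\,d\sigma$ and $g\,dU=\int[g^\tau]\,d\tau$ belong to $\cX^1$ and $\cY^1$ by \eqref{eq:leafnorm}. Hence
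\begin{equation}\label{eq:corr}
\int g\circ f^n\,h\,d\mme=\lambda_s^n\langle f_*^n(h\,dS),g\,dU\rangle .
\end{equation}
In particular, for $m=\mme$, the multiplicity of $\lambda_s\nu$ in \eqref{eq:expansion} is the rank of
\begin{equation}\label{eq:rank}
(h,g)\mapsto\langle\Pi_\nu(h\,dS),g\,dU\rangle .
\end{equation}

\section{The resonances of the measure of maximal entropy}\label{sec:visible}
We must understand when the rank of \eqref{eq:rank} can be smaller than $\dim V^1_\nu$.

\subsection{Restriction to the stable leaves}\ \\
Let $u=F_t(s)$ be the stable leaf in $\bR^2$ with $F_t(0)=t$, and let $\cI$ be any compact interval. Primes denote derivatives in $s$. We need the following standard fact, also proved in the Appendix.

\begin{lem}\label{lem:jacobian}
We have $\partial_tF_t(s)=\exp\int_0^sw_t$, where $t\mapsto w_t$ is bounded and continuous from $\bR$ to $\cC^j(\cI)$, for every $j$.
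\end{lem}

Let $\cC^{-r}$ be the dual of the space of $\cC^r$ functions supported in $\cI$. For $b\in\cX^0$ and $F\in\cC^{r+1}(\cI)$ with $|F'|<\frac12$, the restriction of $b$ to the graph of $F$ is
\[
b|_F=\sum_k\hat b(k)e^{2\pi i(k_uF(s)+k_ss)} .
\]
Consider the $k$-th term as a $\cC^{-r}$ valued function of $F$, with $F'$ in a bounded subset of $\cC^r$. Its $j$-th derivative is bounded by $\Const|\hat b(k)||k|^j$. When $|k_u|<|k_s|$, integration by parts gains a factor $|k|^{-r}$. Now $\hat b(k)$ decays rapidly for $|k_u|>|k_s|$ and grows at most polynomially elsewhere. Thus, on such a set of $F$,
\begin{equation}\label{eq:restriction}
F\mapsto b|_F\in\cC^{-r}\ \text{ is }\cC^j\text{ with bounded derivatives, if }r\geq r(b,j).
\end{equation}
For a test function $\varphi$ with small support, Fubini's formula
\[
\int b\varphi\,dx=\int\big\langle b|_{F_t},\varphi(F_t(\cdot),\cdot)\,\partial_tF_t\big\rangle dt
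\]
holds term by term. So $b=0$ if $b$ restricts to zero on every stable leaf.

For $\omega=\omega_udu+\omega_sds\in\cX^1$ we put $\Phi_t=\omega_s|_{F_t}+F_t'\,\omega_u|_{F_t}$. Then $\langle\omega,[\psi]\rangle=\langle\Phi_t,\psi\rangle$ for $\psi$ on the leaf $F_t$. We say that $\omega$ \emph{vanishes on $E^s$} if $\Phi_t=0$ for all $t$ and all $\cI$. By \eqref{eq:intersection} and its extension $\langle T_*\omega,[\psi]\rangle=\pm\langle\omega,[\psi\circ T]\rangle$, this property is preserved by $T_*$.

\begin{lem}\label{lem:local}
If $\omega\in\cX^1$ and $\langle\omega,g\,dU\rangle=0$ for all $g\in\cC^\infty$, then $\omega$ vanishes on $E^s$.
\end{lem}
\begin{proof}
Fix $t_0$ and a smooth $\psi$ supported in $\cI$. Let $\vartheta\geq0$ be smooth, equal to one on $[-1,1]$ and supported in $[-2,2]$. Take for $g$ the periodisation of
\[
g_\ve(u,s)=\psi(s)\,\vartheta\left(\frac{u-F_{t_0}(s)}{\ve\,\partial_tF_{t_0}(s)}\right).
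\]
If $m$ is the Stieltjes measure of the increasing function $t\mapsto U(t,0)$, the hypothesis reads $\int\langle\Phi_t,g_\ve(F_t(\cdot),\cdot)\rangle\,m(dt)=0$.

Write $t=t_0+\ve\tau$. By Lemma \ref{lem:jacobian}, the argument of $\vartheta$ on the leaf $F_t$ is $\tau+o(1)$ in $\cC^r(\cI)$, uniformly for $|\tau|\leq3$. Since the leaves are ordered, the integrand vanishes for $|\tau|\geq3$ when $\ve$ is small. For $|\tau|\leq 3$ it equals $\vartheta(\tau)\langle\Phi_{t_0},\psi\rangle+o(1)$, by \eqref{eq:restriction}. Setting $B_\ve=[t_0-\ve,t_0+\ve]$, we obtain
\[
|\langle\Phi_{t_0},\psi\rangle|\,m(B_\ve)=o(m(B_{3\ve})).
\]
If $\langle\Phi_{t_0},\psi\rangle\neq0$, then $m(B_\ve)$ decays faster than any power of $\ve$. This is impossible, because $H^{-1}$ is H\"older.
\end{proof}

\subsection{Eigencurrents which vanish on the stable bundle}\ \\
The next result is the heart of the argument.

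\begin{prop}\label{prop:key}
Suppose that $\omega\in\cX^1\setminus\{0\}$ vanishes on $E^s$ and that $T_*\omega=z\omega$, $z\neq0$. Then $E^s$ is $\cC^\infty$.
\end{prop}

Formally, $\theta=-\omega_s/\omega_u$, where $\omega_s$ and $\omega_u$ are smooth across the stable leaves. The problem is to divide by a distribution. We let $a_t=\omega_u|_{F_t}$, and we write simply $a$ when the leaf is clear from the test function. The hypotheses of the Proposition are in force in the next two lemmata.

\begin{lem}\label{lem:nondeg}
For each $r$ there is $K$ such that every stable segment of length $\delta\leq1$ supports a smooth $\psi$ with $\langle a,\psi\rangle=1$ and $\|\psi\|_{\cC^r}\leq K\delta^{-K}$.
\end{lem}
\begin{proof}
If all the $a_t$ vanished, so would $\omega_s|_{F_t}=-F_t'a_t$, and then $\omega=0$. Hence, by continuity, there is a test function $\psi_*$ such that $|\langle a_t,\psi_*\rangle|\geq1$ on an open interval of $t$. By minimality, there is $L$ such that each stable segment of length $L$ in $\bT^2$ contains one of the corresponding plaques. Such a segment therefore supports a function $\psi_0$ with $\langle a,\psi_0\rangle=1$ and $\|\psi_0\|_{\cC^r}\leq\Const$.

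Write $DT^{-1}\partial_u=e\,\partial_u+\tilde eX$. The coefficients are uniformly smooth along the stable leaves, and $e$ is bounded away from zero because $E^s$ is invariant. Evaluate $z\omega=T_*\omega$ on $\partial_u$ and integrate against $\psi$ along a stable leaf.\footnote{The change of variables holds for smooth forms. It extends to $\omega$ because both sides are continuous on $\cB^{N,1}$.} The term containing $\tilde e$ drops out, since $\omega$ vanishes on $E^s$. We obtain
\[
z\langle a,\psi\rangle=\langle a,e_1\cdot\psi\circ T\rangle ,
\]
where $e_1$ is the product of $e$ and the Jacobian along the leaf. Both $e_1$ and $1/e_1$ are uniformly smooth along the leaves.

So the operation $\psi_0\mapsto z\,(\psi_0/e_1)\circ T^{-1}$ preserves the pairing with $a$, moves the support by $T$, and multiplies the $\cC^r$ norm by at most a constant. A segment of length $\delta$ reaches length $L$ after at most $\Const(1+|\ln\delta|)$ iterates of $T^{-1}$. Applying the operation this many times proves the Lemma.
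\end{proof}

\begin{lem}\label{lem:division}
Let $r$ be large, $j\in\bN$ and $\gamma\in(0,1)$. For all $t\in\bR$ and all $v$ in a given bounded subset of $\cC^\infty(\cI)$,
\[
\|v\|_{\cC^j}\leq\Const\|a_tv\|_{\cC^{-r}}^{\gamma}.
\]
\end{lem}
\begin{proof}
We may assume that $0<M:=\|v\|_\infty\leq1$. For every $\eta>0$, interpolation with a high derivative gives $\|v\|_{\cC^{j+r}}\leq\Const M^{1-\eta}$. Hence $|v|\geq M/2$ on an interval $\cJ\subset\cI$ of length $\Const^{-1}M^\eta$, and $\|1/v\|_{\cC^r(\cJ)}\leq\Const M^{-1-r\eta}$. Take $\psi$ supported in $\cJ$ as in Lemma \ref{lem:nondeg}. Then
\[
1=\langle a_tv,\psi/v\rangle\leq\Const M^{-1-(r+K)\eta}\|a_tv\|_{\cC^{-r}}.
\]
This is the claim with exponent $(1-\eta)/(1+(r+K)\eta)$, which exceeds $\gamma$ for small $\eta$. Since $\|a_tv\|_{\cC^{-r}}$ is bounded, the Lemma follows.
\end{proof}

\begin{proof}[{\bfseries Proof of Proposition \ref{prop:key}}]
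Take $\cI=[0,1]$. By Lemma \ref{lem:jacobian} and \eqref{eq:restriction} we can differentiate $\Phi_t=0$ with respect to $t$. After dividing by $\partial_tF_t$ we find
\begin{equation}\label{eq:ode}
a_tw_t=-b_t,\qquad b_t:=(\partial_u\omega_s)|_{F_t}+F_t'\,(\partial_u\omega_u)|_{F_t}.
\end{equation}
As functions of $t$, both $a$ and $b$ are as regular as $F$, which has one more derivative than $w$. This allows a bootstrap.

Say that a bounded continuous map $y$ from $\bR$ to a Banach space is $\cC^{m-}$ if its $\cC^{m-\eta}$ norm is finite for all $\eta\in(0,1)$. For $m=0$ we impose no further condition. Let $\Delta_\ve y_t=y_{t+\ve}-y_t$. By the classical description of H\"older spaces through finite differences, $y$ is $\cC^{m-}$ if and only if $\sup_t\|\Delta_\ve^my_t\|=O(\ve^{m-\eta})$ for all $\eta>0$.

Suppose that $w$ is $\cC^{m-}$ with values in each $\cC^j(\cI)$. For $m=0$ this is Lemma \ref{lem:jacobian}. Then the same holds for $\partial_tF$, so $F_t-t$ is $\cC^{(m+1)-}$ with values in each $\cC^j(\cI)$. By \eqref{eq:restriction}, $a$ and $b$ are $\cC^{(m+1)-}$ with values in $\cC^{-r}$, for some $r$. The discrete Leibniz rule applied to \eqref{eq:ode} gives
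\[
a_t\,\Delta_\ve^{m+1}w_t=-\Delta_\ve^{m+1}b_t-\sum_{i=1}^{m+1}\binom{m+1}{i}\Delta_\ve^ia_t\;\Delta_\ve^{m+1-i}w_{t+i\ve}.
\]
The right hand side is $O(\ve^{m+1-\eta})$ in $\cC^{-r}$, for every $\eta>0$ and uniformly in $t$. The functions $\Delta_\ve^{m+1}w_t$ lie in a bounded subset of $\cC^\infty(\cI)$. So Lemma \ref{lem:division} shows that they are $O(\ve^{m+1-\eta})$ in $\cC^j(\cI)$, for all $j$ and $\eta>0$. Thus $w$ is $\cC^{(m+1)-}$.

By induction, $(t,s)\mapsto(F_t(s),s)$ is a $\cC^\infty$ diffeomorphism of the strip $\bR\times(0,1)$. This strip projects onto $\bT^2$, so $E^s$ is $\cC^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:res}}\ \\
(a) By Lemma \ref{lem:smooth}, neither $E^s$ nor $E^u$ is $\cC^\infty$. The elements of $V^1_\nu$ which vanish on $E^s$ form a $T_*$ invariant subspace. By Proposition \ref{prop:key} it contains no eigenvector, so it is trivial. Hence, by Lemma \ref{lem:local}, the currents $g\,dU$ separate the points of $V^1_\nu$.

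The linear functionals on $V^1_\nu$, composed with $\Pi_\nu$, form a finite dimensional subspace of $\cY^1$ on which $(T^{-1})_*$ acts invertibly. The same argument, applied to $f^{-1}$, shows that no nonzero element of this subspace annihilates all the $h\,dS$. That is, $h\mapsto\Pi_\nu(h\,dS)$ is onto $V^1_\nu$.

So the rank of \eqref{eq:rank} is $\dim V^1_\nu$, and $\{1\}\uplus\Rbm=\lambda_s\Sigma_1$. We conclude by Lemma \ref{lem:cohomology}, since $\lambda_s\det A=\lambda_u^{-1}$.

(b) We may assume that $U=u$. Then $h\mme=du\wedge h\,dS\in\cX^2$, and
\[
\int g\circ f^n\,h\,d\mme=(\det A)^n\langle f_*^n(h\mme),g\rangle .
\]
Suppose that $b\in\cY^0$ annihilates all the $h\mme$. Then $b\,du$ annihilates all the $h\,dS$, so it vanishes on $E^u$ by Lemma \ref{lem:local}. This means that $b$ restricts to zero on each unstable leaf, hence $b=0$. As above, $h\mapsto\Pi_\nu(h\mme)$ is onto $V^2_\nu$, and \eqref{eq:sigma02} gives $\Rbm=\cR_+$.

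For the second equality we use a commutation relation, as in \cite{FGL19,BKL22}. Let $\cD b=du\wedge db=\partial_sb\,du\wedge ds$. The stable direction of $A$ has quadratic irrational slope, so $|k_s|\geq\Const^{-1}|k|^{-1}$ for $k\in\bZ^2\setminus\{0\}$. Thus the kernel of $\cD:\cX^0\to\cX^2$ is the space of constants, which is $V^0_1$. Its range consists of the currents of zero mean, and so contains $V^2_\nu$ for every $\nu\neq\det A$.

Since $f_*\cD=\lambda_u^{-1}\cD f_*$, uniqueness of expansions gives $\Pi_{\nu/\lambda_u}\cD=\cD\Pi_\nu$. Hence $\cD:V^0_\nu\to V^2_{\nu/\lambda_u}$ is injective unless $\nu=1$, and onto unless $\nu/\lambda_u=\det A$. By \eqref{eq:sigma02}, $(\det A)\cR_+=\lambda_u^{-1}\cR_-$, that is, $\cR_+=\lambda_s\cR_-$.

(c) This is (b) for $f^{-1}$, because $\cR(f^{-1},\mme)=\cR(f,\mme)$.\qed

\begin{proof}[{\bfseries Proof of Corollary \ref{cor:rigid}}]
In case (a) there is a resonance of modulus $\Lambda^{-2}$. By uniqueness of expansions, some correlation is then not $o(\Lambda^{-2n})$. If $f$ preserves a smooth area, then $\mu_+=\mu_-$. If this measure is $\mme$, Lemma \ref{lem:smooth} shows that $H=(U,S)$ is a $\cC^\infty$ diffeomorphism. Conversely, for a linear map the correlations of smooth functions decay superexponentially, by Fourier series.
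\end{proof}

\section{Observables of finite smoothness}\label{sec:finite}
In this section we prove Theorem \ref{thm:rate}. Let $J_n=\|Df^n|_{E^u}\|$. Recall that, for small $\delta$, the sum of $J_n^{-p}$ over a maximal $(n,\delta)$-separated set is comparable to $e^{nP_+(p)}$. Also, the $(n,\delta)$ Bowen balls have $\mme$ measure comparable to $\Lambda^{-n}$. By bounded distortion,
\begin{equation}\label{eq:pressure}
\int J_n^{-p}\,d\mme\geq\Const^{-1}\Lambda^{-n}e^{nP_+(p)}.
\end{equation}

\subsection{The upper bound}\ \\
For $\phi,\psi$ as in section \ref{sec:leaves}, let
\[
\cE_n(\phi,\psi)=I_n(\phi,\psi)-\Lambda^n\int\phi\,dU\int\psi\,dS .
\]
By \eqref{eq:fubini},
\begin{equation}\label{eq:corE}
\Lambda^n\Cor_n(g,h)=\iint\cE_n(h_\sigma,g^\tau)\,d\sigma\,d\tau.
\end{equation}
Moreover, for $i+j\leq n$,
\begin{equation}\label{eq:E}
\cE_n(\phi,\psi)=\cE_{n-i-j}(\phi\circ f^{-i},\psi\circ f^j),\qquad|\cE_0(\phi,\psi)|\leq\Const|\phi|_0|\psi|_0 .
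\end{equation}
The inequality holds because stable and unstable segments of unit length meet in a bounded number of points.

\begin{lem}\label{lem:smoothE}
For each $\kappa\in(\kappa_\infty,\Lambda)$ there is $R$ such that $|\cE_n(\phi,\psi)|\leq\Const\kappa^n|\phi|_R|\psi|_R$ for all $n\geq0$ and all smooth $\phi,\psi$.
\end{lem}
\begin{proof}
By \eqref{eq:E} we may assume that $n\geq n_0$. Consider the bilinear form
\[
B_n(\alpha,\beta)=\sum_{|\nu|\geq\kappa}\langle f_*^n\Pi_\nu\alpha,\beta\rangle-\lambda_s^{-n}\langle\alpha,dU\rangle\langle dS,\beta\rangle
\]
on $\cX^1\times\cY^1$. By Theorem \ref{thm:res}, $\Rbm$ has no element of modulus at least $\kappa/\Lambda$. So \eqref{eq:corr} and uniqueness of expansions give $B_n(h\,dS,g\,dU)=0$ for all smooth $g,h$.

For fixed $\alpha$, $B_n$ is the pairing with an element of $\cX^1$. For fixed $\beta$, it is the pairing with an element of $\cY^1$. Applying Lemma \ref{lem:local} in each variable in turn, we get $B_n([\phi],[\psi])=0$. The Lemma now follows from \eqref{eq:spectral}, \eqref{eq:leafnorm} and \eqref{eq:intersection}.
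\end{proof}

Next we approximate a $\cC^p$ function at the scales set by the dynamics.

\begin{lem}\label{lem:approx}
Fix $p,L>0$ and $R\in\bN$. Let $\phi\in\cC^p$ be supported in an unstable segment of length $L$. There are smooth compactly supported functions $\phi_j$, $j\geq0$, on the same leaf such that, with $\phi_{-1}=0$,
\[
|(\phi_j-\phi_{j-1})\circ f^{-j}|_R+|(\phi-\phi_j)\circ f^{-j}|_0\leq\Const e^{jP_+(p)}\|\phi\|_{\cC^p}.
\]
\end{lem}
\begin{proof}
Assume $\|\phi\|_{\cC^p}=1$. In the parameter $u$, the restriction of $f^j$ to the leaf is a diffeomorphism $f_j$ of $\bR$. Let $W_{j,i}=f_j^{-1}[i-1,i+1]$. By the usual distortion estimates, each derivative of $f_j^{-1}$ of positive order is $O(|W_{j,i}|)$ on $[i-1,i+1]$.

Choose $\vartheta\in\cC_c^\infty((-1,1))$ whose integer translates add up to one. Let $\pi_{j,i}$ be the Taylor polynomial of $\phi$ at $f_j^{-1}(i)$, of degree $\lceil p\rceil-1$, and set
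\[
\phi_j=\sum_i\vartheta(f_j-i)\,\pi_{j,i}.
\]
On $W_{j,i}$ we have $|\phi-\pi_{j,i}|\leq\Const|W_{j,i}|^p$. For $j\geq1$,
\[
\phi_j-\phi_{j-1}=\sum_{i,i'}\vartheta(f_j-i)\,\vartheta(f_{j-1}-i')\,(\pi_{j,i}-\pi_{j-1,i'}).
\]
Each $W_{j,i}$ meets a bounded number of the $W_{j-1,i'}$, all of comparable length. For these, the polynomial $\pi_{j,i}-\pi_{j-1,i'}$ is $O(|W_{j,i}|^p)$ on $W_{j,i}$. So its $m$-th derivative is $O(|W_{j,i}|^{p-m})$ there. After composition with $f_j^{-1}$, each summand thus has $\cC^R$ norm $O(|W_{j,i}|^p)$. For $j=0$ the required bound on $\phi_0$ is immediate.

Both quantities in the statement are then at most $\Const\sum_i|W_{j,i}|^p$, summed over the $W_{j,i}$ within a bounded distance of the support of $\phi$. The corresponding points $f_j^{-1}(i)$ are $(j+1,\delta)$-separated for some $\delta=\delta(L)$, and $|W_{j,i}|$ is comparable to $J_j^{-1}$ at these points. Hence the sum is $O(e^{jP_+(p)})$.
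\end{proof}

Now let $\kappa\in(\kappa(p,q),\Lambda)$ and $\|h\|_{\cC^p},\|g\|_{\cC^q}\leq1$. Take $R$ from Lemma \ref{lem:smoothE}. Apply Lemma \ref{lem:approx} to $\phi=h_\sigma$, and its symmetric version to $\psi=g^\tau$. Then
\[
\begin{split}
\cE_n(\phi,\psi)={}&\sum_{i+j\leq n}\cE_n(\phi_i-\phi_{i-1},\psi_j-\psi_{j-1})\\
&+\sum_{i\leq n}\cE_n(\phi_i-\phi_{i-1},\psi-\psi_{n-i})+\cE_n(\phi-\phi_n,\psi).
\end{split}
\]
By \eqref{eq:E} and the two lemmata, each term of the first sum is $O(\kappa^{n-i-j}\kappa^i\kappa^j)$. The remaining terms reduce to $\cE_0$ by \eqref{eq:E}, and each of them is $O(\kappa^n)$. Thus \eqref{eq:corE} gives $|\Cor_n(g,h)|\leq\Const(n+1)^2\kappa^n\Lambda^{-n}$. This proves the upper bound.

\subsection{The lower bound}\ \\
Suppose first that $\kappa_\infty>0$. Let $\xi\in\Rbm$ have modulus $\kappa_\infty/\Lambda$, and pick smooth $g,h$ with $c_\xi(\cdot;g,h)\neq0$. By \eqref{eq:expansion}, a suitable polynomial in the shift $n\mapsto n+1$ turns $\Cor_n(g,h)$ into $\xi^n+o(|\xi|^n)$. The new sequence is $\Cor_n(\tilde g,h)$, where $\tilde g$ is a finite linear combination of the $g\circ f^j$. So the lower limit in Theorem \ref{thm:rate} is at least $\kappa_\infty/\Lambda$.

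For the pressure term we use the Hilbert--Schmidt norm of $Df^n$ to define
\[
g_0=e^{2\pi ix_2}-\mme(e^{2\pi ix_2}),\qquad\delta_n=\|Df^n\|^{-1},\qquad h_n=\delta_n^p\cdot\overline{g_0}\circ f^n .
\]
Note that $\delta_n$ is smooth and comparable to $J_n^{-1}$. Also, $g_0$ does not vanish, since $\mme$ has full support. So \eqref{eq:pressure} yields
\begin{equation}\label{eq:lower}
\Cor_n(g_0,h_n)=\int\delta_n^p\,|g_0|^2\circ f^n\,d\mme\geq\Const^{-1}\Lambda^{-n}e^{nP_+(p)}.
\end{equation}

It remains to check that $\|h_n\|_{\cC^p}\leq\Const$. First, $|D^jf^n|\leq\Const J_n^j$ pointwise for each $j\geq1$. Indeed, for $j\geq2$ the chain rule and induction on $j$ give $D^jf^{m+1}=(Df\circ f^m)D^jf^m+O(J_m^j)$. Hence $|D^jf^n|\leq\Const\sum_{m<n}(J_n/J_m)J_m^j\leq\Const J_n^j$.

It follows that $|D^jh_n|\leq\Const\delta_n^{p-j}$ for each $j$, and that the $\delta_n$ are uniformly Lipschitz. This settles the case of integer $p$. Otherwise let $j=\lfloor p\rfloor$ and fix a small $c>0$. If $|x-y|\leq c\,\delta_n(x)$, we estimate $D^jh_n(x)-D^jh_n(y)$ by means of $D^{j+1}h_n$. If not, then $\delta_n(x),\delta_n(y)\leq\Const|x-y|$, and we estimate the two terms separately. In both cases the result is $O(|x-y|^{p-j})$.

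The term $P_-(q)$ is obtained by symmetry. This completes the proof of Theorem \ref{thm:rate}.\qed

\section{Maps of low regularity}\label{sec:low}
Here $f$ is only $\cC^{1+\alpha}$. We keep the notation $u,s,U,S,h_\sigma$, but we do not use Lemma \ref{lem:coord}. We need the classical equidistribution of unstable segments \cite{Bowen75,BL02}. Consider unstable segments $W$ of length bounded above and below, carrying probability densities $\varrho$ of bounded H\"older norm. For each $\gamma>0$ there is $\tau_0<1$ such that
\begin{equation}\label{eq:standard}
\Big|\int_WG\circ f^n\,\varrho-\mu_+(G)\Big|\leq\Const\tau_0^n\|G\|_{\cC^\gamma}.
\end{equation}

For a distribution $m$ on $\bT^2$ let $\|m\|_*^2=\sum_{k\neq0}|k|^{-2}|\hat m(k)|^2$. Given Lipschitz $g,h$, set $\tilde g=g\circ H^{-1}$, $\tilde h=h\circ H^{-1}$ and
\[
x_j=\|(\partial_u\tilde h)\circ A^{-j}\|_*,\qquad y_j=\|(\partial_s\tilde g)\circ A^j\|_* .
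\]

\begin{lem}\label{lem:fourier}
$\displaystyle\Lambda^n|\Cor_n(g,h)|\leq\Const\Big(\sum_{j=0}^nx_jy_{n-j}+\|h\|_\infty y_n+\|g\|_\infty x_n\Big)$.
\end{lem}
\begin{proof}
Let $k^{(j)}=(\lambda_u^{-j}k_u,\lambda_s^{-j}k_s)$, and let $\hat g,\hat h$ be the Fourier coefficients of $\tilde g,\tilde h$. Then $\Cor_n(g,h)=\sum_{k\neq0}\hat h(k)\hat g(-k^{(n)})$, while
\[
x_j^2=4\pi^2\sum_{k\neq0}\frac{|k_u|^2|\hat h(k)|^2}{|k^{(j)}|^2},\qquad
y_{n-j}^2=4\pi^2\sum_{k\neq0}\frac{\Lambda^{2n}|k_s|^2|\hat g(-k^{(n)})|^2}{|k^{(j)}|^2}.
\]
The ratio $|k^{(j)}_u|/|k^{(j)}_s|$ is divided by $\Lambda^2$ at each step. If it lies in $[\Lambda^{-1},\Lambda]$ for some $j\in[0,n]$, then $|k^{(j)}|^2\leq\Lambda|k_uk_s|$. By Cauchy--Schwarz, the frequencies with a given such $j$ contribute at most $\Const\Lambda^{-n}x_jy_{n-j}$. All the other frequencies satisfy $|k|=|k_s|$ or $|k^{(n)}|=\Lambda^{-n}|k_u|$. They contribute at most $\Lambda^{-n}\|\tilde h\|_{L^2}y_n$ and $\Lambda^{-n}\|\tilde g\|_{L^2}x_n$, respectively.
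\end{proof}

Fix $L$ so that each $h_\sigma$ is supported in the interior of the segment $W_\sigma=\{S=\sigma,\ |U|\leq L\}$. Let $h_\sigma'$ be the derivative of $h_\sigma$ with respect to arc length, in the direction of increasing $U$. It has zero integral. Identifying densities with measures, we have
\begin{equation}\label{eq:du}
(\partial_u\tilde h)\circ A^{-j}=\int(H\circ f^j)_*h_\sigma'\,d\sigma ,
\end{equation}
where $\sigma$ ranges over a bounded interval.

Let $\cP_i$, $i\geq0$, be the nested partitions of $W=W_\sigma$ into $2^{\lfloor i\log_2\Lambda\rfloor}$ arcs of equal $U$-length. For $\cJ\in\cP_i$, the length of $f^i\cJ$ is bounded above and below. For $\zeta\in L^2(W)$ and $i\geq1$, let $D_i\zeta$ be the difference between the conditional expectations of $\zeta$ on $\cP_i$ and on $\cP_{i-1}$, with respect to arc length.

\begin{lem}\label{lem:martingale}
There is $\tau<1$ such that $\|(H\circ f^j)_*D_i\zeta\|_*\leq\Const\tau^{|i-j|}\|D_i\zeta\|_{L^2}$ for all $i\geq1$ and $j\geq0$.
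\end{lem}
\begin{proof}
Write $v=D_i\zeta$ and $m=(H\circ f^j)_*v$, and assume $\|v\|_{L^2}=1$. We first show that, for some $\tau_1<1$,
\begin{equation}\label{eq:lowfreq}
|\hat m(k)|\leq\Const|k|\tau_1^{|i-j|}.
\end{equation}
If $i>j$, then $v$ has zero mean on each arc of $\cP_{i-1}$. The image of such an arc under $H\circ f^j$ has diameter $O(\Lambda^{j-i})$, and \eqref{eq:lowfreq} follows. If $i\leq j$, then $v$ is constant on each $\cJ\in\cP_i$. By bounded distortion, $f^i$ sends the normalised arc length on $\cJ$ to a uniformly H\"older density. Apply \eqref{eq:standard} on each $f^i\cJ$, with $G=e^{-2\pi ik\cdot H}$ and $n=j-i$. The terms $\mu_+(G)$ cancel because $\int v=0$, and we again get \eqref{eq:lowfreq}.

Next we treat high frequencies. The map $H\circ f^j$ sends each arc of $\cP_j$ to a straight segment of bounded length. This meets a ball of radius $\ve$ in a bounded number of pieces of length $O(\ve)$. Since $H^{-1}$ is H\"older and distortion is bounded, the preimage of the ball in $W$ has length at most $\Const\ve^\beta$, for some $\beta>0$.

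Convolve $m$ with the uniform probability on a ball of radius $c/R$, with $c$ small and $R\geq1$. By Parseval's identity,
\[
\sum_{|k|\leq R}|\hat m(k)|^2\leq\Const R^2\iint_{d(Hf^jx,Hf^jy)\leq1/R}|v(x)v(y)|\,dx\,dy\leq\Const R^{2-\beta},
\]
where we used $2|v(x)v(y)|\leq|v(x)|^2+|v(y)|^2$. Summing over dyadic shells for $|k|>R$, and using \eqref{eq:lowfreq} for $|k|\leq R$, we get
\[
\|m\|_*^2\leq\Const\big(R^2\tau_1^{2|i-j|}+R^{-\beta}\big).
\]
The choice $R=\tau_1^{-|i-j|/2}$ proves the Lemma.
\end{proof}

\begin{proof}[{\bfseries Proof of Theorem \ref{thm:low}}]
Since $h_\sigma'=\sum_{i\geq1}D_ih_\sigma'$ in $L^2$, Lemma \ref{lem:martingale} and \eqref{eq:du} give
\[
x_j\leq\Const\int\sum_{i\geq1}\tau^{|i-j|}\|D_ih_\sigma'\|_{L^2}\,d\sigma .
\]
The $y_j$ satisfy the symmetric estimate.

(a) If $h\in\cC^r$ with $r>1$, the functions $h_\sigma'$ are uniformly H\"older, because the leaves are uniformly $\cC^{1+\alpha}$. The arcs of $\cP_i$ are exponentially short, so $\|D_ih_\sigma'\|_{L^2}$ decays exponentially. Therefore $x_j\leq\Const\tau_2^j\|h\|_{\cC^r}$ and $y_j\leq\Const\tau_2^j\|g\|_{\cC^r}$ for some $\tau_2<1$. Lemma \ref{lem:fourier} gives \eqref{eq:BKL} for any $\kappa\in(\tau_2,1)$.

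(b) The $D_ih_\sigma'$ are orthogonal. So Young's and Minkowski's inequalities give $\sum_jx_j^2\leq\Const\|h\|_{\operatorname{Lip}}^2$, and likewise $\sum_jy_j^2\leq\Const\|g\|_{\operatorname{Lip}}^2$. Now apply Cauchy--Schwarz in Lemma \ref{lem:fourier}.

(c) We may assume $\ve_n\geq1/n$. By \eqref{eq:lower} with $p=1$, the norms on $\cC^1$ of the functionals $\Lambda^n\Cor_n(g_0,\cdot)$ are bounded below. The uniform boundedness principle gives $h_*\in\cC^1$ such that $\ve_n^{-1}\Lambda^n\Cor_n(g_0,h_*)$ is unbounded. By linearity we may take $h_*$ real and supported in a small disc.

In the standard coordinates of the torus, $\Psi(x_1,x_2)=(x_1+th_*(x),x_2)$ is, for small $t\neq0$, a $\cC^1$ diffeomorphism which is $\cC^1$ close to the identity. Let $h\in\cC^\infty$ equal $x_1$ near the disc. Then $g_0\circ\Psi=g_0$ and $h\circ\Psi=h+th_*$. The $\cC^1$ Anosov map $\Psi\circ f\circ\Psi^{-1}$ has entropy $\htop$ and measure of maximal entropy $\Psi_*\mme$. Its correlation of $g_0$ and $h$ is therefore $\Cor_n(g_0,h)+t\Cor_n(g_0,h_*)$. By (a), the first term is $O(\ve_n\Lambda^{-n})$, which concludes the proof.
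\end{proof}

\section{Conclusion and comparisons}\label{sec:conclusion}
For Anosov maps of the two-torus, the results of \cite{Baladi22,Forni22,BKL22,Galli} bound the correlations from above. Lemma \ref{lem:cohomology} is the equality of spectra conjectured in \cite[Section 5]{BKL22}. We claim little novelty for it, since it can also be read from the factorisation of the zeta function used in \cite{Baladi22}. What is new in Theorem \ref{thm:res} is the passage from the spectrum to the correlations, through Proposition \ref{prop:key}. Cases (b) and (c) show that the two can really differ.

Support properties of resonant states, which bear on a similar question, are proved in \cite{Weich17,LP26}. Resonant one forms of three dimensional flows are studied in \cite{CP22} in connection with the invariant bundles.

The pressure terms in Theorem \ref{thm:rate} have the form of the known bounds on essential spectral radii \cite{GuLa03,BT08}, so their presence in the upper bound is to be expected. The Theorem shows that they are attained by correlations, for every map. Compare the essential decorrelation rate studied in \cite{CE04}.

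In finite smoothness, \cite[Corollary 2.5]{Baladi22} gives $\kappa<1$ above a threshold of regularity which depends on the Lyapunov exponents. For area preserving maps it asks for more than three derivatives of $f$, and a footnote there indicates that slightly more than one derivative of the observables then suffices. Theorem \ref{thm:low}(a) removes the threshold. For $\cC^1$ observables and $f\in\cC^r$, $r>2$, the bound of \cite{Forni22} is $O(n^2e^{-n\htop})$. Theorem \ref{thm:low}(b) removes the factor $n^2$, and part (c) shows that no further gain is possible.

We have not decided whether superexponential mixing of $\mme$ forces a smooth conjugacy to $A$ when no area is preserved. By Theorem \ref{thm:res}, a counterexample is the same thing as a map with exactly one $\cC^\infty$ invariant foliation and with $\cR_+=\cR_-=\emptyset$.

\appendix
\section{Proofs of Lemmata \ref{lem:smooth}, \ref{lem:coord} and \ref{lem:jacobian}}
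Recall that, for a $\cC^\infty$ Anosov map of a surface, the bundles $E^s,E^u$ are $\cC^1$ and the leaves are uniformly $\cC^\infty$.

\begin{proof}[{\bfseries Proof of Lemma \ref{lem:smooth}}]
The argument is well known, compare \cite{dlL92}. Clearly (ii) implies (i). It also implies (iii), since the conditional measures of $\mme$ on the unstable leaves are proportional to $dU$.

Assume (i). The return map of the stable foliation to a smooth closed transversal is a $\cC^\infty$ circle diffeomorphism. The function $U$ conjugates it to a rotation whose rotation number is a quadratic irrational. By Herman's theorem \cite{Herman79}, for such rotation numbers the conjugacy is a $\cC^\infty$ diffeomorphism. Since $U$ is constant on the leaves, (ii) follows.

Assume (iii). On almost every unstable segment, $dU$ is proportional to the SRB conditional density. By continuity and full support, this holds on every segment. That density is positive and uniformly smooth along the leaves. So $U$ is uniformly smooth along the unstable leaves, with nonzero derivative, and it is constant along the stable ones. Journ\'e's lemma \cite{Journe88} states that a function which is uniformly $\cC^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $\cC^\infty$. This gives (ii).
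\end{proof}

\begin{proof}[{\bfseries Proof of Lemma \ref{lem:coord}}]
Let $e^s,e^u$ be the unit fields spanning $E^s,E^u$ along which $S$ and $U$, respectively, increase. Cover $\bT^2$ by finitely many boxes, each with a $\cC^1$ first integral $t_i$ of $E^s$ such that $dt_i(e^u)\geq1$. Let $\{\vartheta_i\}$ be a subordinate smooth partition of unity.

In each box, a branch of $U$ is a strictly increasing continuous function of $t_i$. Let $\varpi$ be a common modulus of continuity of the inverse functions. Interpolate linearly between the points where $U\in\delta\bZ$, and then mollify. This gives $\cC^1$ functions $U_i$ of $t_i$ such that $|U_i-U|\leq2\delta$ and $dU_i(e^u)\geq\delta/\varpi(\delta)$ on the support of $\vartheta_i$.

The function $\tilde u=U+\sum_i\vartheta_i(U_i-U)$ is $\cC^1$ on $\bR^2$, the difference $\tilde u-u$ is periodic, and
\[
d\tilde u=\sum_i\vartheta_i\,dU_i+\sum_i(U_i-U)\,d\vartheta_i .
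\]
Hence $d\tilde u(e^s)=O(\delta)$, while $\delta^{-1}d\tilde u(e^u)\to\infty$ uniformly as $\delta\to0$. Construct $\tilde s$ symmetrically. For small $\delta$,
\[
|d\tilde u(e^s)|<\tfrac1{10}d\tilde s(e^s),\qquad|d\tilde s(e^u)|<\tfrac1{10}d\tilde u(e^u).
\]
These inequalities survive a $\cC^1$ small smoothing of $\tilde u$ and $\tilde s$. They also hold with $\tilde u=U$ if $U$ is a smooth submersion. They show that $(\tilde u,\tilde s)$ is a local diffeomorphism of $\bT^2$. Being homotopic to the identity, it is a diffeomorphism, and it is the required conjugacy.
\end{proof}

\begin{proof}[{\bfseries Proof of Lemma \ref{lem:jacobian}}]
Since $F_t'(s)=\theta(F_t(s),s)$ and $\theta\in\cC^1$, the formula holds with $w_t(s)=w(F_t(s),s)$, where $w=\partial_u\theta=\operatorname{div}X$ is continuous.

Write $Df\,X=c\,X\circ f$ and $G=\ln|c^{-1}\det Df|$. The function $G$ is $\cC^1$ and uniformly smooth along the stable leaves. Pulling back the identity $L_X(du\wedge ds)=w\,du\wedge ds$ by $f$ gives $w=c\,w\circ f-XG$. Iterating,
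\[
w=-\sum_{n\geq0}X(G\circ f^n).
\]
Along the stable leaves, every derivative of $f^n$ of positive order decays exponentially. Hence the $w_t$ are bounded in each $\cC^j(\cI)$. They depend continuously on $t$ in $\cC^0(\cI)$, and so, by interpolation, in each $\cC^j(\cI)$.
\end{proof}

\end{document}
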